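# Lepowsky–Wilson bases for all standard modules of $\mathrm A_{r-1}^{(1)}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct explicit bases of the principal vacuum spaces of the standard modules of $\mathrm A_{r-1}^{(1)}$, for every rank, level and highest weight. The basis vectors are ordered monomials in $Z$-operators. They are indexed by coloured partitions subject to a condition on three consecutive parts. For $\mathrm A_1^{(1)}$ at level $3$ they are the bases that Lepowsky and Wilson used to prove the Rogers–Ramanujan identities. Spanning and linear independence are both proved by representation theory, so we obtain vertex operator proofs of identities of Rogers–Ramanujan type in every rank. The bases also identify the maximum part statistic of cylindric partitions with a natural filtration of the vacuum space. In particular, the two-variable Andrews–Schilling–Warnaar sums, multiplied by $(q)_\infty$, are bigraded characters.

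**Contents.** 1. Introduction. 2. Cylindric partitions and pivots. 3. $Z$-operators and the basis theorem. 4. Free fermions. 5. Relations. 6. Proof of the basis theorem. 7. Types $\mathrm A_1^{(1)}$ and $\mathrm A_2^{(1)}$. 8. On other affine types.

## 1. Introduction

The Rogers–Ramanujan identities
$$\sum_{n\ge0}\frac{q^{n^2}}{(q)_n}=\frac1{\theta(q;q^5)},\qquad \sum_{n\ge0}\frac{q^{n^2+n}}{(q)_n}=\frac1{\theta(q^2;q^5)}\tag{1.1}$$
can be read as identities of $q$-series, as theorems about partitions, or as statements about bases of modules for an affine Lie algebra. This paper concerns the third reading, in arbitrary rank. We write
$$(a;q)_n=\prod_{0\le t<n}(1-aq^t),\qquad (q)_n=(q;q)_n,\qquad \theta(a;q)=(a;q)_\infty(q/a;q)_\infty .$$

Let $L(\lambda)$ be the standard module of $\mathrm A_{r-1}^{(1)}$ with highest weight $\lambda=c_0\Lambda_0+\dots+c_{r-1}\Lambda_{r-1}$, level $\ell=c_0+\dots+c_{r-1}$ and highest weight vector $v_\lambda$. It is the tensor product of a Fock space for the principal Heisenberg subalgebra with a *vacuum space* $\Omega(\lambda)$. The graded dimension of $\Omega(\lambda)$ is the *principal character*. By the Weyl–Kac formula and Lepowsky's numerator formula it equals
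$$\chi(\Omega(\lambda))=\frac{(q^{r+\ell};q^{r+\ell})_\infty^{r-1}}{(q)_\infty^{r-1}}\prod_{1\le i<j\le r}\theta\big(q^{\,j-i+c_i+\dots+c_{j-1}};q^{r+\ell}\big).\tag{1.2}$$

For $r=2$ and $\ell=3$ these are the products in (1.1). Lepowsky and Wilson [LW1] introduced operators $Z(d)$ on $\Omega(\lambda)$ and showed that the vectors
$$Z(d_1)\cdots Z(d_N)v_\lambda,\qquad d_i-d_{i+1}\ge2,\tag{1.3}$$
with $d_N\ge1$ or $d_N\ge 2$ according to $\lambda$, form a basis. This proves (1.1). All levels of $\mathrm A_1^{(1)}$ were treated by Lepowsky and Wilson [LW2] and by Meurman and Primc [MP]. Kožić and Primc [KP] later gave quasi-particle bases for the same modules.

The problem left by this work is to find such bases for other affine Lie algebras. For $\mathrm A_{r-1}^{(1)}$ with $r\ge3$, the results we know of are confined to small levels. They include those of Misra [Mi] at level $2$ and of Tsuchioka [Ts] for $\mathrm A_2^{(1)}$ at level $3$. To our knowledge, no basis valid at all levels has been known for any $r\ge3$.

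The $q$-series side has advanced much further. Andrews, Schilling and Warnaar [ASW] found sum-sides for many principal characters of $\mathrm A_2^{(1)}$. Kanade and Russell [KR] conjectured a completion of this family, with an extra variable $z$ recording the maximum part of a cylindric partition, and proved it in moduli $5$–$8$ and $10$. Warnaar [Wa] proved their conjecture at $z=1$, and Chern, Nguyen, Tran and Wakhare [CNTW] proved it for all $z$. Huang, Lau and Ono [HLO] obtained manifestly non-negative sum-sides in every rank, for coprime $r,\ell$ and the balanced profile. These proofs compute generating functions and do not produce vectors in $\Omega(\lambda)$.

We solve the basis problem for all $r$, $\ell$ and $\lambda$. The parts of our partitions are *slices*, that is, integer vectors $s=(s_0,\dots,s_{r-1})$ with $s_a-s_{a-1}\le c_a$ for all $a\in\mathbb Z/r$. To each slice we attach an operator $Z_s$ on $\Omega(\lambda)$ of degree $s_0+\dots+s_{r-1}$. It is an explicit combination of the $Z$-operators of products of at most $\ell$ root currents. Theorem 3.1 states that the vectors
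$$Z_{s^{(1)}}Z_{s^{(2)}}\cdots Z_{s^{(N)}}v_\lambda\tag{1.4}$$
form a basis of $\Omega(\lambda)$ as $s^{(1)}>\dots>s^{(N)}>0$ runs over the *pivot chains* of Definition 2.2. For $r=2$ and $\ell=3$, (1.4) reduces to (1.3).

For instance, take $\lambda=3\Lambda_0$ for $\mathrm A_2^{(1)}$. The vacuum space has dimension $5$ in degree $6$, and our basis is
$$Z_{(4,1,1)}v_\lambda,\quad Z_{(3,3,0)}v_\lambda,\quad Z_{(3,2,1)}v_\lambda,\quad Z_{(3,1,0)}Z_{(2,0,0)}v_\lambda,\quad Z_{(2,2,0)}Z_{(2,0,0)}v_\lambda .\tag{1.5}$$

The proof does not use a product formula for cylindric partitions. Together with (1.2), it therefore gives a vertex operator proof of a partition identity for every $\lambda$ (Corollary 3.3).

The basis also explains the variable $z$ of [KR]: it counts the operators in (1.4) (Corollary 3.2). In the example above, let $\Omega^{[N]}$ be the span of the monomials with at most $N$ factors. Corollary 3.2 and the mod $6$ identity of [KR] give
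$$\sum_{N\ge0}z^N\chi\big(\Omega^{[N]}/\Omega^{[N-1]}\big)=(q)_\infty\sum_{i,j\ge0}\frac{z^iq^{i^2-ij+j^2+i+j}}{(q)_{i+j}(q)_{i+j+1}}\begin{bmatrix}i+j\\ i\end{bmatrix}_{q^3}.\tag{1.6}$$

Several ingredients have earlier sources.

- Pivots were introduced by Kurşungöz and Ömrüuzun Seyrek [KÖ], who split a cylindric partition into an ordinary partition and a chain of pivots. That decomposition is an instance of Stanley's theory of $P$-partitions [St]. Combined with the product formula of [GK, Bo], it already implies the counting identity in Corollary 3.3. What is new here is the basis, together with the resulting proof of that identity.
- Fused currents for $\mathrm A_1^{(1)}$ appear in [MP, KP].
- Our products of fermions are modelled on the wedge constructions of [KMPY].
- Our quadratic relation is of Garnir type. Sottile and Sturmfels [SS] give a commutative straightening law on the same lattice of slices.
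- The spanning argument adapts Garsia's descent bases for Cohen–Macaulay posets [Ga].

The observation connecting these is that the Heisenberg subalgebra imposes one linear relation on the $Z_s$ in each degree, with all coefficients non-zero. These relations play the role of Garsia's system of parameters.

## 2. Cylindric partitions and pivots

Fix $r\ge2$ and a composition $c=(c_0,\dots,c_{r-1})$ of $\ell\ge1$. Subscripts $a$ are read modulo $r$. For an integer vector $u$, we write $|u|$ for the sum of its entries, and we compare vectors componentwise.

### 2.1. Slices

**Definition 2.1.** A *slice* is a vector $s\in\mathbb Z^r$ such that
$$k_a(s):=c_a+s_{a-1}-s_a\ge0\qquad\text{for all }a.$$
Its *degree* is $|s|$. Its *colour* is the composition $k(s)=(k_0(s),\dots,k_{r-1}(s))$ of $\ell$.

The colour determines $s$ up to adding a constant vector. Hence a slice is determined by its colour and degree, and each degree contains finitely many slices.

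A *cell* is a pair $(a,j)$ with $a\in\mathbb Z/r$ and $j\ge1$. Order the cells by the relations
$$(a,j)<(a,j+1),\qquad (a-1,j)<(a,j+c_a).$$
We identify a slice $s\ge0$ with the set of cells $\{(a,j):j\le s_a\}$. These sets are exactly the finite order ideals.

A *cylindric partition* of profile $c$ is a finitely supported, order-reversing map from the cells to $\mathbb Z_{\ge0}$. Let $F_c(z,q)$ be their generating function, with $z$ marking the maximum entry and $q$ the sum of the entries. The cells with entry at least $i$ form a slice $s^{(i)}$. Therefore
$$F_c(z,q)=\sum_{N\ge0}\ \sum_{s^{(1)}\ge\dots\ge s^{(N)}>0}z^Nq^{|s^{(1)}|+\dots+|s^{(N)}|}.\tag{2.1}$$
As in [CW, KR], put $G_c(z,q)=(zq;q)_\infty F_c(z,q)$.

### 2.2. Pivot chains

Fix a *numbering*, that is, an order-preserving bijection $\nu$ from the cells to $\mathbb Z_{>0}$. Our results hold for every numbering. A convenient one is the *column numbering*, which lists the cells $(a,j)$, $0\le a<r$, in lexicographic order of
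$$\big(j-c_1-\dots-c_a,\ a\big).$$

Given slices $s^{(1)}\ge\dots\ge s^{(N)}\ge0$, put $s^{(N+1)}=0$ and let $s^{(0)}$ be the set of all cells.

**Definition 2.2.** The term $s^{(i)}$ is a *pivot* if some cell of $s^{(i)}\setminus s^{(i+1)}$ has a larger number than some cell of $s^{(i-1)}\setminus s^{(i)}$. The sequence is a *pivot chain* if all of its terms are pivots. The empty sequence is a pivot chain.

A pivot chain is strictly decreasing. We regard it as a coloured partition with parts $|s^{(i)}|$ and colours $k(s^{(i)})$. For the column numbering, the condition on an interior part depends only on three consecutive colours and the two differences between the corresponding parts.

For $\mathbf s=(s^{(1)},\dots,s^{(N)})$ we write $|\mathbf s|=\sum_i|s^{(i)}|$ and $N(\mathbf s)=N$.

**Lemma 2.3** (cf. [St, KÖ]). We have
$$\sum_{\mathbf s\ \text{pivot chain}}z^{N(\mathbf s)}q^{|\mathbf s|}=G_c(z,q).$$

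*Proof.* Take a sequence occurring in (2.1). List the cells of $s^{(N)}$, then those of $s^{(N-1)}\setminus s^{(N)}$, and so on, ending with $s^{(0)}\setminus s^{(1)}$. Within each block use increasing order of $\nu$.

Every initial segment of this list is an order ideal, hence a slice. A descent of $\nu$ along the list can occur only at the end of one of the $s^{(i)}$. The initial segments ending at descents form a pivot chain $\mathbf d$, and $\mathbf d$ produces the same list.

Conversely, the list of a pivot chain $\mathbf d$ has its descents exactly at the terms of $\mathbf d$. The sequences that produce this list are obtained by adding to $\mathbf d$ an arbitrary finite multiset of non-empty initial segments. There is one such segment of each positive degree, so these additions contribute the factor $1/(zq;q)_\infty$. ∎

## 3. $Z$-operators and the basis theorem

### 3.1. The principal realization

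We recall the standard realization of $\mathrm A_{r-1}^{(1)}$ by periodic matrices; see [KRa]. Let $E_{ij}$, $i,j\in\mathbb Z$, be the matrix units of $\widehat{\mathfrak{gl}}_\infty$, let $K$ be its central element, and let $\omega=e^{2\pi i/r}$. Put
$$\alpha_n=\sum_iE_{i-n,i}\quad(n\ne0),\qquad X_a(x)=K+(\omega^a-1)\sum_{i,j}\omega^{ai}x^{i-j}E_{ij}\quad(a\not\equiv0).\tag{3.1}$$
The affine Lie algebra $\hat{\mathfrak g}$ of type $\mathrm A_{r-1}^{(1)}$, without its derivation, is spanned by $K$, the $\alpha_n$ with $r\nmid n$, and the coefficients of the root currents $X_a(x)$. Its lowering generators are $f_a=\sum_{i\equiv a}E_{i,i-1}$.

We have $[\alpha_m,\alpha_n]=m\delta_{m+n,0}K$, and the $\alpha_{rn}$ commute with $\hat{\mathfrak g}$. In the principal grading, $E_{ij}$ raises degree by $i-j$ and $v_\lambda$ has degree $0$.

The vacuum space $\Omega=\Omega(\lambda)$ consists of the vectors of $L(\lambda)$ killed by all $\alpha_n$ with $n>0$ and $r\nmid n$. One has
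$$L(\lambda)=\mathbb C[\alpha_{-n}:n>0,\ r\nmid n]\otimes\Omega .$$
Let $\pi:L(\lambda)\to\Omega$ be the projection along $\sum_{n>0,\,r\nmid n}\alpha_{-n}L(\lambda)$. The restrictions of the $\pi X_a(x)$ to $\Omega$ are the $Z$-operators of Lepowsky and Wilson.

### 3.2. The operators $Z_s$

Let $P(u)=r^{-2}(1+u+\dots+u^{r-1})^2$. For $\mathbf a\in(\mathbb Z/r)^\ell$ with non-zero entries $a'_1,\dots,a'_k$, define
$$X(\mathbf a;x)=(\ell-k)!\,\Big(\prod_{1\le i<j\le k}P(x_j/x_i)\Big)X_{a'_1}(x_1)\cdots X_{a'_k}(x_k)\Big|_{x_1=\dots=x_k=x}.\tag{3.2}$$
Lemma 4.1 shows that this specialization is well defined on $L(\lambda)$ and symmetric in the entries of $\mathbf a$. Let $Z(\mathbf a;x)$ be the restriction of $\pi X(\mathbf a;x)$ to $\Omega$.

We say that $\mathbf b\in(\mathbb Z/r)^\ell$ has *type* $k(s)$ if exactly $k_a(s)$ of its entries equal $a$, for each $a$. For a slice $s$, choose such a $\mathbf b$ and define
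$$Z_s=r^{-\ell}\sum_{\mathbf a\in(\mathbb Z/r)^\ell}\omega^{-\mathbf a\cdot\mathbf b}\,[x^{|s|}]\,Z(\mathbf a;x).\tag{3.3}$$
This operator on $\Omega$ raises degree by $|s|$. By (4.7) below, the $Z_s$ with $|s|=d$ span the same space of operators as the coefficients $[x^d]Z(\mathbf a;x)$.

For a sequence $\mathbf s$ of slices, write $Z_{\mathbf s}=Z_{s^{(1)}}\cdots Z_{s^{(N)}}$. Let $\Omega^{[N]}$ be the span of all vectors $Z_{\mathbf s}v_\lambda$ with $N(\mathbf s)\le N$, where the slices are arbitrary. Put $\Omega^{[-1]}=0$.

### 3.3. The theorem

**Theorem 3.1.** Let $r\ge2$, let $\lambda=\sum_ac_a\Lambda_a$ be dominant integral of level $\ell\geq1$, and fix any numbering. The vectors $Z_{\mathbf s}v_\lambda$, where $\mathbf s$ runs over all pivot chains, form a basis of $\Omega(\lambda)$. Those with $N(\mathbf s)\le N$ form a basis of $\Omega^{[N]}$.

The proof occupies Sections 4–6. Lemma 2.3 and (1.2) give two immediate consequences.

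**Corollary 3.2.** We have
$$\sum_{N\ge0}z^N\chi\big(\Omega^{[N]}/\Omega^{[N-1]}\big)=G_c(z,q).$$

**Corollary 3.3.** The generating function $\sum q^{|\mathbf s|}$ of pivot chains equals the product (1.2).

## 4. Free fermions

### 4.1. The Fock space

Let $\mathcal F=\bigoplus_{p\in\mathbb Z}\mathcal F_p$ be the space of semi-infinite wedges in vectors $e_n$, $n\in\mathbb Z$. Its subspace $\mathcal F_p$ of charge $p$ has vacuum vector $|p\rangle=e_{p-1}\wedge e_{p-2}\wedge\cdots$.

Let $\psi_n$ be wedging by $e_n$, let $\psi_n^*$ be its adjoint, and put $\psi(x)=\sum_n\psi_nx^n$. The $\psi_n$ anticommute, and each vector is killed by $\psi_n$ for $n\ll0$. The element $K$ acts as $1$. The element $E_{ij}$ acts as $\psi_i\psi_j^*$, with $1$ subtracted when $i=j<0$.

Let $T$ be the shift $e_n\mapsto e_{n+1}$. It commutes with every $\alpha_n$, and $T\psi_nT^{-1}=\psi_{n+1}$. We also have $[\alpha_n,\psi(x)]=x^n\psi(x)$. Put
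$$\Gamma_\pm(x)=\exp\Big(\sum_{n>0}\frac{x^{\mp n}}n\alpha_{\pm n}\Big).$$
The boson–fermion correspondence [KRa] gives the following formulas on $\mathcal F_p$:
$$\psi(x)=x^p\,T\,\Gamma_-(x)\Gamma_+(x)^{-1},\qquad X_a(x)=\omega^{ap}\,\Gamma_-(\omega^ax)\Gamma_-(x)^{-1}\Gamma_+(\omega^ax)^{-1}\Gamma_+(x).\tag{4.1}$$
With the convention $X_0(x)=1$, it follows that
$$\psi(\omega^ax)=x^p\,T\,\Gamma_-(x)X_a(x)\Gamma_+(x)^{-1}\qquad\text{for all }a\in\mathbb Z/r.\tag{4.2}$$

Choose $\mathbf p\in\mathbb Z^\ell$ with exactly $c_a$ entries congruent to $a$, for each $a$. Put $\mathcal F_{\mathbf p}=\mathcal F_{p_1}\otimes\dots\otimes\mathcal F_{p_\ell}$. The vector $v_\lambda=|p_1\rangle\otimes\dots\otimes|p_\ell\rangle$ generates a copy of $L(\lambda)$ under the diagonal action of $\hat{\mathfrak g}$. On tensor products, $\alpha_n$ and $\Gamma_\pm$ now refer to the diagonal action, and $T$ means $T^{\otimes\ell}$.

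The vectors of $\Omega$ are also killed by $\alpha_{rn}$ for $n>0$. Hence
$$\widetilde L:=\mathbb C[\alpha_{-r},\alpha_{-2r},\dots]\,L(\lambda)=\mathbb C[\alpha_{-1},\alpha_{-2},\dots]\otimes\Omega .\tag{4.3}$$
We extend $\pi$ to $\widetilde L$ by requiring $\pi\alpha_{-n}=0$ for all $n>0$.

**Lemma 4.1.** The specialization (3.2) is well defined on $\mathcal F_{\mathbf p}$. Its coefficients preserve $L(\lambda)$ and $\widetilde L$, and
$$X(\mathbf a;x)=\sum_{\sigma\in S_\ell}X_{a_{\sigma(1)}}(x)\otimes\dots\otimes X_{a_{\sigma(\ell)}}(x).$$

*Proof.* We use $\Gamma_+(x)\Gamma_-(y)=(1-y/x)^{-1}\Gamma_-(y)\Gamma_+(x)$, valid on a single copy of $\mathcal F$. For $a,b\not\equiv0$, the product $X_a(x_1)X_b(x_2)$ on $\mathcal F_p$ is its normally ordered form multiplied by
$$\frac{(1-u)(1-\omega^{b-a}u)}{(1-\omega^{-a}u)(1-\omega^bu)},\qquad u=x_2/x_1.$$
After multiplication by $P(u)$, this factor is a polynomial that vanishes at $u=1$.

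Expand each current in (3.2) as a sum over the tensor factors. Each resulting term is a Laurent polynomial times a normally ordered product. When it is applied to a vector, the exponents of each $x_i$ are bounded below. So the specialization involves only finite sums, and it preserves every $\hat{\mathfrak g}$-submodule.

Terms with two currents in the same tensor factor vanish. Since $P(1)=1$, the remaining terms give the stated formula. ∎

### 4.2. Slices as modes

For $\mathbf b\in\mathbb Z^\ell$, define $s(\mathbf b)\in\mathbb Z^r$ by
$$s(\mathbf b)_a=\sum_{j=1}^\ell\left(\Big\lceil\frac{b_j-a}r\Big\rceil-\Big\lceil\frac{p_j-a}r\Big\rceil\right).\tag{4.4}$$
Then $s(\mathbf p)=0$. Raising $b_j$ by one raises the coordinate $s(\mathbf b)_a$ with $a\equiv b_j$ by one, and leaves the other coordinates unchanged.

**Lemma 4.2.**

1. The vector $s(\mathbf b)$ is a slice of degree $|\mathbf b|-|\mathbf p|$, and $\mathbf b\bmod r$ has type $k(s(\mathbf b))$. Every slice arises in this way.
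2. If $\mathbf b\ge\mathbf p$, then $s(\mathbf b)\ge0$.
3. If $s$ is a slice with $s\ge s(\mathbf b)$, then $s=s(\mathbf b')$ for some $\mathbf b'\ge\mathbf b$.

*Proof.* The difference $\lceil(b-a+1)/r\rceil-\lceil(b-a)/r\rceil$ is $1$ if $b\equiv a$ and $0$ otherwise. Hence $k_a(s(\mathbf b))=\#\{j:b_j\equiv a\}$. Adding $r$ to $b_1$ adds $(1,\dots,1)$ to $s(\mathbf b)$. This gives (1), and (2) is clear.

For (3), suppose $e=s-s(\mathbf b)$ is non-zero. By induction on $|e|$, it suffices to find $a$ with $e_a>0$ and $k_a(s(\mathbf b))>0$, for we may then raise an entry $b_j\equiv a$ by one. If $e$ is constant, any $a$ with $k_a(s(\mathbf b))>0$ will do. Otherwise choose $a$ with $e_a>e_{a-1}$. Then $k_a(s(\mathbf b))=k_a(s)+e_a-e_{a-1}>0$. ∎

Define operators on $\mathcal F^{\otimes\ell}$ by
$$\Phi_{\mathbf b}=\sum_{\substack{\mathbf u\equiv\mathbf b\bmod r\\ |\mathbf u|=|\mathbf b|}}\ \sum_{\sigma\in S_\ell}\psi_{u_{\sigma(1)}}\otimes\dots\otimes\psi_{u_{\sigma(\ell)}}.\tag{4.5}$$
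All tensor products of operators are ordinary ones, without signs. The sum is finite on each vector.

The operator $\Phi_{\mathbf b}$ depends only on $|\mathbf b|$ and the multiset of residues of $\mathbf b$, hence only on $s(\mathbf b)$. We may therefore define an operator on $\mathcal F_{\mathbf p}$ by
$$Y_s=T^{-1}\Phi_{\mathbf b},\qquad s=s(\mathbf b).$$
Writing $\mathbf b+n$ for $\mathbf b+(n,\dots,n)$, we have $\Phi_{\mathbf b}T^{-1}=T^{-1}\Phi_{\mathbf b+1}$.

By (4.2) and Lemma 4.1,
$$Y(\mathbf a;x):=x^{-|\mathbf p|}\,T^{-1}\sum_{\sigma\in S_\ell}\bigotimes_{j=1}^\ell\psi(\omega^{a_{\sigma(j)}}x)=\Gamma_-(x)X(\mathbf a;x)\Gamma_+(x)^{-1}.\tag{4.6}$$
Thus the coefficients of $Y(\mathbf a;x)$ preserve $\widetilde L$, and $\pi Y(\mathbf a;x)=Z(\mathbf a;x)$ on $\Omega$. Expanding the fermions in modes gives
$$[x^d]\,Y(\mathbf a;x)=\sum_{|s|=d}\Big(\sum_{\mathbf b\text{ of type }k(s)}\omega^{\mathbf a\cdot\mathbf b}\Big)Y_s .$$
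Fourier inversion on $(\mathbb Z/r)^\ell$ shows that $Y_s$ is given by (3.3) with $Y$ in place of $Z$. In particular, $Y_s$ preserves $\widetilde L$ and raises degree by $|s|$. On $\Omega$ we obtain
$$Z_s=\pi Y_s,\qquad [x^d]\,Z(\mathbf a;x)=\sum_{|s|=d}\Big(\sum_{\mathbf b\text{ of type }k(s)}\omega^{\mathbf a\cdot\mathbf b}\Big)Z_s .\tag{4.7}$$

## 5. Relations

### 5.1. Removing the Heisenberg algebra

Put $\rho_n(\mathbf a)=\sum_j\omega^{na_j}$. For all $n\neq0$ we have
$$[\alpha_n,Y(\mathbf a;x)]=\rho_n(\mathbf a)\,x^n\,Y(\mathbf a;x).\tag{5.1}$$
Let
$$E(\mathbf a;x)=\exp\Big(\sum_{n>0}\frac{\rho_n(\mathbf a)x^n}{\ell n}\alpha_{-n}\Big).$$
For $w\in\Omega$, the series $E(\mathbf a;x)^{-1}Y(\mathbf a;x)w$ is killed by every $\alpha_n$ with $n>0$, because $[\alpha_n,\alpha_{-n}]=\ell n$. It therefore equals its image under $\pi$, which gives
$$Y(\mathbf a;x)w=E(\mathbf a;x)Z(\mathbf a;x)w\qquad(w\in\Omega).\tag{5.2}$$

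**Lemma 5.1.** We have $\Omega=\bigcup_N\Omega^{[N]}$.

*Proof.* Let $\Omega'$ be the union, and put $L'=\mathbb C[\alpha_{-1},\alpha_{-2},\dots]\Omega'$. This space is stable under all $\alpha_n$. By (4.7), (5.1) and (5.2), it is stable under the coefficients of $Y(\mathbf a;x)$. By (4.6), it is then stable under those of $X(\mathbf a;x)$.

Since $X((a,0,\dots,0);x)=(\ell-1)!\,X_a(x)$ for $a\not\equiv0$, the space $L'$ is a $\hat{\mathfrak g}$-module containing $v_\lambda$. Hence $L(\lambda)\subseteq L'$. Applying $\pi$ gives $\Omega\subseteq\Omega'$. ∎

For slices $s,s'$ and $w\in\Omega$, put
$$\mathcal W(s,s';w)=\operatorname{span}\{Z_uZ_{u'}w:\ |u|>|s|,\ |u|+|u'|=|s|+|s'|\},$$
where $u,u'$ are slices.

**Lemma 5.2.** We have $\pi Y_sY_{s'}w-Z_sZ_{s'}w\in\mathcal W(s,s';w)$.

*Proof.* By (5.1), $\pi Y(\mathbf a;x)\alpha_{-n}=-\rho_{-n}(\mathbf a)x^{-n}\pi Y(\mathbf a;x)$ for $n>0$. Together with (5.2), this gives
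$$\pi Y(\mathbf a;x)Y(\mathbf a';x')w=\exp\Big(-\sum_{n>0}\frac{\rho_{-n}(\mathbf a)\rho_n(\mathbf a')}{\ell n}\Big(\frac{x'}x\Big)^n\Big)Z(\mathbf a;x)Z(\mathbf a';x')w .$$
Take the coefficient of $x^{|s|}x'^{|s'|}$, and apply the Fourier transform (3.3) in $\mathbf a$ and in $\mathbf a'$.

The constant term of the exponential contributes $Z_sZ_{s'}w$. The term in $(x'/x)^n$ contributes products of operators of degrees $|s|+n$ and $|s'|-n$. For $n>0$ these lie in $\mathcal W(s,s';w)$ by (4.7). Only finitely many $n$ contribute, since $\Omega$ has no vectors of negative degree. ∎

### 5.2. Linear relations and initial conditions

**Lemma 5.3.** For every $d\ne0$,
$$\sum_{|s|=d}\frac{\ell!}{k_0(s)!\cdots k_{r-1}(s)!}\,Z_s=0.\tag{5.3}$$
Moreover, $Z_sv_\lambda=0$ unless $s\ge0$, and $Z_0v_\lambda\in\mathbb Cv_\lambda$.

*Proof.* Relation (5.3) is (4.7) at $\mathbf a=0$, where $Z(0;x)=\ell!$.

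A term $\psi_{u_1}\otimes\dots\otimes\psi_{u_\ell}$ of $\Phi_{\mathbf b}$ kills $v_\lambda$ unless $\mathbf u\ge\mathbf p$. In that case $s(\mathbf b)=s(\mathbf u)\ge0$ by Lemma 4.2. The last assertion holds because the part of $\Omega$ of degree $0$ is $\mathbb Cv_\lambda$. ∎

### 5.3. Quadratic relations

**Lemma 5.4.** If $s\not\ge s'$, then $Z_sZ_{s'}w\in\mathcal W(s,s';w)$ for every $w\in\Omega$.

*Proof.* We show that
$$Y_sY_{s'}w\in\operatorname{span}\{Y_uY_{u'}w:\ |u|>|s|,\ |u|+|u'|=|s|+|s'|\}.\tag{5.4}$$
The lemma then follows by applying $\pi$ and using Lemma 5.2 on both sides.

Write $s=s(\mathbf b)$ and $s'=s(\mathbf b')$, so that $Y_sY_{s'}=T^{-2}\Phi_{\mathbf b+1}\Phi_{\mathbf b'}$. Choose $a$ with $s_a<s'_a$, and write
$$b_j+1=A_j+rn_j,\quad a+1-r<A_j\le a+1;\qquad b'_j=B_j+rn'_j,\quad a+1\le B_j\le a+r .$$
Then $\lceil(b_j-a)/r\rceil=n_j$ and $\lceil(b'_j-a)/r\rceil=n'_j+1$. Put $U_0=\sum_jn_j$ and $U'_0=\sum_jn'_j$. The inequality $s_a<s'_a$ becomes
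$$U_0-U'_0\le\ell-1.\tag{5.5}$$
The list $C=(A_1,\dots,A_\ell,B_1,\dots,B_\ell)$ has the $A_j$ as its $\ell$ smallest entries.

Let $\psi^n(t)=\sum_k\psi_{n+rk}t^k$. For a list $D$ of $\ell$ integers, put
$$\Phi(D;t)=\sum_{\sigma\in S_\ell}\bigotimes_{j=1}^\ell\psi^{D_{\sigma(j)}}(t).$$
The coefficient of $t^U$ in $\Phi(D;t)$ is the operator (4.5) with the residues of $D$ and with sum $|D|+rU$. In particular,
$$\Phi_{\mathbf b+1}=[t^{U_0}]\Phi(A;t),\qquad \Phi_{\mathbf b'}=[t^{U'_0}]\Phi(B;t).$$

Now sum over all $\ell$-element subsets $I$ of $\{1,\dots,2\ell\}$:
$$g(t,t')=\sum_I\Phi(C_I;t)\,\Phi(C_{I^c};t')\,w=2^{-\ell}\sum_{\tau\in S_{2\ell}}\Big(\bigotimes_{j=1}^\ell\Delta_{C_{\tau(j)},\,C_{\tau(\ell+j)}}(t,t')\Big)w ,$$
where
$$\Delta_{n,n'}(t,t')=\psi^n(t)\psi^{n'}(t')+\psi^{n'}(t)\psi^n(t').$$
The fermions anticommute, so $\Delta_{n,n'}$ is antisymmetric in $t$ and $t'$. For the same reason, its value on any vector has exponents bounded below in both variables. That value is therefore divisible by $t-t'$.

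It follows that the homogeneous component of $g$ of degree $U_0+U'_0$ is a Laurent polynomial
$$\sum_Ug_U\,t^Ut'^{\,U_0+U'_0-U}$$
which is divisible by $(t-t')^\ell$ and satisfies $g_U=(-1)^\ell g_{U_0+U'_0-U}$.

Work modulo the span of the $g_U$ with $U>U_0$. By the symmetry, only the coefficients with $U'_0\le U\le U_0$ can survive. By (5.5), there are at most $\ell$ of these, and their exponents are consecutive. A non-zero multiple of $(t-t')^\ell$ cannot be supported on such a set. Hence
$$g_{U_0}\in\operatorname{span}\{g_U:U>U_0\}.\tag{5.6}$$

The summand of $g_U$ indexed by $I$ has the form $T^2Y_uY_{u'}w$, with $|u|+|u'|=|s|+|s'|$ and
$$|u|-|s|=|C_I|-|A|+r(U-U_0).$$
For $U\ge U_0$ this difference is non-negative. It vanishes only if $U=U_0$ and $C_I$ equals $A$ as a multiset. In that case $C_{I^c}$ equals $B$ as a multiset, and the summand is $T^2Y_sY_{s'}w$. At least one such $I$ exists, and all of them enter with coefficient $1$. Thus (5.6) implies (5.4). ∎

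## 6. Proof of the basis theorem

### 6.1. Spanning

We show that every vector $Z_{\mathbf s}v_\lambda$ with $N$ factors is a combination of pivot monomials with at most $N$ factors. Put
$$e(\mathbf s)=\sum_{i=1}^N(i-1)|s^{(i)}|=\sum_{i=2}^N\big(|s^{(i)}|+\dots+|s^{(N)}|\big).$$
If $e(\mathbf s)<0$, then one of the tail sums on the right is negative, and so $Z_{\mathbf s}v_\lambda=0$. We may therefore use induction on $N$ and then on $e(\mathbf s)$.

Fix $N\geq1$ and the degrees $|s^{(1)}|,\dots,|s^{(N)}|$. This leaves finitely many sequences $\mathbf s$. We work modulo the span of the monomials that have fewer factors, or $N$ factors and a smaller value of $e$.

If $s^{(i)}\not\ge s^{(i+1)}$ for some $i<N$, apply Lemma 5.4 to these two factors. Every resulting monomial has a smaller value of $e$, so $Z_{\mathbf s}v_\lambda\equiv0$. If $s^{(N)}\not>0$, then $Z_{\mathbf s}v_\lambda\equiv0$ by Lemma 5.3. It remains to treat sequences with
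$$s^{(1)}\ge\dots\ge s^{(N)}>0.\tag{6.1}$$

For these we use downward induction on
$$\nu(\mathbf s)=\sum_{i=1}^N\ \sum_{y\in s^{(i)}}\nu(y).$$
Suppose that $s^{(i)}$ is not a pivot. Then $s^{(i)}\setminus s^{(i+1)}$ consists of the lowest-numbered cells of $s^{(i-1)}\setminus s^{(i+1)}$.

We have $|s^{(i)}|>0$, and all coefficients in (5.3) are non-zero. So $Z_{\mathbf s}v_\lambda$ is a combination of monomials in which $s^{(i)}$ is replaced by a different slice $u$ of the same degree.

If the new sequence violates (6.1), its monomial is congruent to $0$. Otherwise, $u\setminus s^{(i+1)}$ is a different subset of $s^{(i-1)}\setminus s^{(i+1)}$ of the same size, so the new sequence has a strictly larger value of $\nu$. This completes the induction.

The pivot monomials with at most $N$ factors therefore span $\Omega^{[N]}$. By Lemmas 5.1 and 2.3, we obtain the coefficientwise inequality
$$\chi(\Omega)\le G_c(1,q).\tag{6.2}$$

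### 6.2. Linear independence

**Lemma 6.1.** For every $N\geq0$, the vectors $Y_{s^{(1)}}\cdots Y_{s^{(N)}}v_\lambda\in\widetilde L$, with $s^{(1)}\ge\dots\ge s^{(N)}\ge0$, are linearly independent.

*Proof.* For each such $\mathbf s$, use Lemma 4.2(3) to choose
$$\mathbf b^{(1)}\ge\dots\ge\mathbf b^{(N)}\ge\mathbf p\qquad\text{with}\qquad s(\mathbf b^{(i)})=s^{(i)}.$$
Then
$$y_{\mathbf s}:=T^NY_{s^{(1)}}\cdots Y_{s^{(N)}}v_\lambda=\Phi_{\mathbf b^{(1)}+N-1}\Phi_{\mathbf b^{(2)}+N-2}\cdots\Phi_{\mathbf b^{(N)}}v_\lambda .$$
Also put
$$w_{\mathbf s}=\bigotimes_{j=1}^\ell\psi_{b^{(1)}_j+N-1}\,\psi_{b^{(2)}_j+N-2}\cdots\psi_{b^{(N)}_j}|p_j\rangle .$$
In the $j$th factor, the subscripts are strictly decreasing and at least $p_j$. So $w_{\mathbf s}$ belongs to the standard wedge basis of $\mathcal F^{\otimes\ell}$.

Let $\mathbf t$ be another such sequence. Consider a term
$$\bigotimes_j\psi_{u^{(1)}_j}\cdots\psi_{u^{(N)}_j}|p_j\rangle$$
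of $y_{\mathbf t}$ that equals $\pm w_{\mathbf s}$. For each $j$, the numbers $u^{(i)}_j$ are a permutation of the numbers $b^{(i)}_j+N-i$.

Suppose that some of these permutations are non-trivial, and let $i$ be the first position moved by any of them. Then $|t^{(h)}|=|s^{(h)}|$ for $h<i$, while $|t^{(i)}|<|s^{(i)}|$. If all the permutations are trivial, then $\mathbf t=\mathbf s$ and the sign is $+$. Such a term does occur in $y_{\mathbf s}$.

Order the sequences by any refinement of the lexicographic order on their degrees. The matrix of coefficients of $w_{\mathbf s}$ in $y_{\mathbf t}$ is then triangular, with positive diagonal entries. ∎

Apply Lemma 6.1 with $N$ equal to the total degree. By (2.1) and (4.3), we obtain the coefficientwise inequality
$$\frac{\chi(\Omega)}{(q)_\infty}\ge F_c(1,q)=\frac{G_c(1,q)}{(q)_\infty}.\tag{6.3}$$

By (6.2), the series $G_c(1,q)-\chi(\Omega)$ has non-negative coefficients. If it were non-zero, its lowest term would contradict (6.3). Hence $\chi(\Omega)=G_c(1,q)$.

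In each degree, the pivot monomials thus form a spanning set whose size is the dimension. They are therefore a basis of $\Omega$. Section 6.1 then gives the assertion about $\Omega^{[N]}$, and Theorem 3.1 is proved. ∎

## 7. Types $\mathrm A_1^{(1)}$ and $\mathrm A_2^{(1)}$

Throughout this section we use the column numbering.

### 7.1. Type $\mathrm A_1^{(1)}$

Let $r=2$. A slice is described by its degree $d$ and its height $h=k_1(s)\in\{0,\dots,\ell\}$, subject to $d\equiv h-c_1\pmod2$. Adding a cell in row $0$ raises the height by one, and adding a cell in row $1$ lowers it by one.

The lists in the proof of Lemma 2.3 are therefore walks on $\{0,\dots,\ell\}$ starting at $c_1$. Their descents are the peaks of height at least $2$. Consequently, pivot chains are the sequences $(d_i,h_i)$ satisfying the parity condition and
$$2\le h_i\le\ell,\qquad d_i-d_{i+1}\ge|h_i-h_{i+1}|+2,\qquad d_N\ge|h_N-c_1-1|+1 .\tag{7.1}$$

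### 7.2. Mod 5

Now let $r=2$ and $\ell=3$. There are two slices in each degree, and exactly one of them has height at least $2$. Put $Z(d)=[x^d]\,\pi X_1(x)$.

For $d>0$, relations (4.7) and (5.3) show that the operator attached to this slice is $-\frac12Z(d)$ if $h=2$, and $-\frac32Z(d)$ if $h=3$.

The conditions (7.1) reduce to $d_i-d_{i+1}\ge2$. The last part satisfies $d_N\ge1$ for $c=(2,1)$, and $d_N\ge2$ for $c=(3,0)$. We recover the bases (1.3), and hence the identities (1.1).

### 7.3. Mod 6

Let $r=3$ and $c=(3,0,0)$. The slices $s\ge0$ are the partitions $(s_0,s_1,s_2)$ with $s_0-s_2\le3$. The numbering is $\nu(a,j)=3(j-1)+a+1$. The non-empty pivot chains of degree at most $6$ are as follows.

| Degree | Pivot chains |
|---|---|
| 2 | $(2,0,0)$ |
| 3 | $(3,0,0)$; $(2,1,0)$ |
| 4 | $(3,1,0)$; $(2,2,0)$ |
| 5 | $(3,2,0)$; $(3,1,1)$ |
| 6 | $(4,1,1)$; $(3,3,0)$; $(3,2,1)$; $(3,1,0)>(2,0,0)$; $(2,2,0)>(2,0,0)$ |

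The last row gives (1.5). The counts agree with
$$\chi(\Omega(3\Lambda_0))=\frac1{\theta(q^2;q^6)\,\theta(q^3;q^6)}=1+q^2+2q^3+2q^4+2q^5+5q^6+\cdots .$$

### 7.4. All moduli

For $r=3$, the series studied in [KR] are $H_c(z,q)=G_c(z,q)/(q)_\infty$. By [KR, Theorem 5.4] and [CNTW], each of them is a finite linear combination of sums of Andrews–Schilling–Warnaar type.

Corollary 3.2 shows that $(q)_\infty H_c(z,q)$ is the bigraded character of $\bigoplus_N\Omega^{[N]}/\Omega^{[N-1]}$. Theorem 3.1 supplies a basis of this space in every modulus. Equation (1.6) is the case $c=(3,0,0)$.

## 8. On other affine types

We close with two questions that the present method leaves open.

First, our monomials use the fused operators $Z_s$. In general they are not monomials in the root operators $\pi X_a(x)$ alone, as the bases of [LW2, MP] are. It would be interesting to convert Theorem 3.1 into a basis of that kind.

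Second, the proof uses two features of type $\mathrm A$. The modes $\Phi_{\mathbf b}$ are indexed by monomials in $\mathrm{Sym}^\ell\mathbb C^r$, whose weight spaces are one-dimensional, and each quadratic relation in Lemma 5.4 has a single leading monomial. In addition, the Heisenberg subalgebra is accounted for by one linear relation in each degree.

Products of neutral fermions give natural analogues of $\Phi_{\mathbf b}$ for $\mathrm A_{2n}^{(2)}$ and $\mathrm D_{n+1}^{(2)}$. There the contractions between fermions produce further relations, and we do not know what should replace pivot chains.
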